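# Ramanujan graphs of every degree with girth $(\tfrac23-o(1))\log_{d-1}N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge3$ and $c<2/3$. We prove that conditioning a random $d$-regular graph on $N$ vertices to have girth greater than $c\log_{d-1}N$ does not change the limiting joint law of its two extreme nontrivial eigenvalues. With the theorem of Huang, McKenzie and Yau, this shows that about 69% of these high-girth graphs are Ramanujan. In particular, non-bipartite Ramanujan graphs of logarithmic girth exist in every degree and every large admissible order. The constant $2/3$ matches the bound that Lubotzky, Phillips and Sarnak proved for their non-bipartite graphs in special degrees.

## 1. Introduction

Fix $d\ge3$ and put $q=d-1$. For a $d$-regular graph on $N$ vertices with adjacency matrix $A$, let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $A/\sqrt q$. Put $\Lambda_+=\lambda_2$ and $\Lambda_-=-\lambda_N$. The graph is a non-bipartite *Ramanujan graph* if $\Lambda_\pm\le2$.

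The arithmetic Ramanujan graphs combine optimal spectrum with logarithmic girth. We show that these two properties can be combined in every degree.

### Previous results

- **Special degrees.** Lubotzky, Phillips and Sarnak [LPS], Margulis [Ma] and Morgenstern [Mo] constructed Ramanujan graphs when $q$ is a prime power, for sparse sets of orders $N$. Their girth bounds are $(\frac43-o(1))\log_qN$ in the bipartite case and $(\frac23-o(1))\log_qN$ in the non-bipartite case.
- **All degrees, exact spectral bound.** Marcus, Spielman and Srivastava [MSS] obtained bipartite Ramanujan graphs, with no growing girth bound. Huang, McKenzie and Yau [HMY] proved that about 69% of all $d$-regular graphs are Ramanujan. Graphs of logarithmic girth form a superpolynomially small fraction of all regular graphs [MWW], so that theorem does not apply to them.
- **A deterministic construction.** The preprint [O] constructs non-bipartite Ramanujan graphs in every degree. Its main theorem makes no girth claim. Its parameters include a girth exclusion at length $2\cdot10^{-7}\log_qN$; I have not checked whether the output retains it.
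- **All degrees, approximate spectral bound.** Building on [AGS], Paredes [P] obtained girth $c\log_qN$ for $c<1/4$, with $\Lambda_\pm\le2+\delta$ for any fixed $\delta>0$. His cycle removal costs $O(1/\log N)$ in the spectrum, whereas a typical Ramanujan graph has a margin of order $N^{-2/3}$. Linial and Simkin [LS] generate random regular graphs of girth $c\log_qN$ for $c<1$, and report experiments suggesting that they are Ramanujan or nearly so.

To my knowledge, no earlier theorem asserts the existence of Ramanujan graphs of unbounded girth when $q$ is not a prime power.

### New results

Let $\mathbb P_0$ be the uniform law on simple $d$-regular graphs on $[N]$, where $dN$ is even. Let $\mathbb P_g$ be the uniform law on those of girth greater than $g$. Put $a_N=(dqN/(d-2)^2)^{2/3}$.

**Theorem 1.** *Fix $d\ge3$ and $0<c<2/3$, and let $3\le g=g(N)\le c\log_qN$ be an integer. For fixed $s_+,s_-\in\mathbb R$, let*
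$$\mathcal E=\{a_N(\Lambda_+-2)<s_+,\ \ a_N(\Lambda_--2)<s_-\}.$$
*Then $\mathbb P_g(\mathcal E)-\mathbb P_0(\mathcal E)\to0$ as $N\to\infty$.*

**Corollary 2.** *For every $d\ge3$, every $c<2/3$ and every sufficiently large $N$ with $dN$ even, there is a non-bipartite $d$-regular Ramanujan graph on $N$ vertices with girth greater than $c\log_{d-1}N$.*

Indeed, under $\mathbb P_0$ each of $a_N(\Lambda_\pm-2)$ converges to the Tracy–Widom$_1$ law [HMY], whose distribution function $\Phi$ has $\Phi(0)\approx0.83$. Theorem 1 and a union bound give
$$\liminf\mathbb P_g(\Lambda_+<2,\ \Lambda_-<2)\ge2\Phi(0)-1>0.$$
By [HMY, Corollary 1.3], the limit is in fact $\Phi(0)^2\approx0.69$. Bipartite double covers then give bipartite Ramanujan graphs on $2N$ vertices with at least the same girth. We do not reach the bipartite constant $4/3$.

### Method

The guiding idea comes from work of Yu, Li and Xue [YLX] on covariance testing. They show that a global statistic is asymptotically independent of the event that none of many rare local events occurs. They expand that event by Bonferroni's inequalities. In each term they replace the statistic by a nearby *decorrelated* copy, which is independent of the few coordinates involved.

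Here the rare events are short cycles, and the global statistic is a smoothed indicator $f$ of $\mathcal E$. We obtain the decorrelated copy by cutting cycles open with switchings, as in the switching method of [MWW].

In [YLX] the expected number of rare events is bounded. Here it is a power of $N$, so more precision is needed. A switching changes $f$ by about $N^{-1/3}$, which alone would give $c<1/3$. To reach $2/3$, we compare a switching that closes a $k$-cycle with a switching of two independent edges. The second has almost no mean effect, by symmetry. The two differ by about $N^{-1/3}q^{-k/2}$, by expander mixing. The resolvent bounds needed for this comparison are built into $f$, so they are transported from $\mathbb P_0$ to $\mathbb P_g$ together with the conclusion.

## 2. Inputs and parameters

Throughout, $C$ denotes constants depending only on $d$.

A *model graph* is an infinite simple $d$-regular graph in which each component has at most one cycle. The *tree extension* of a finite graph is obtained by attaching infinite trees until every degree is $d$. For a model graph and a sign $\sigma=\pm1$, write $\Gamma_\zeta=(\zeta-\sigma A/\sqrt q)^{-1}$.

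**Lemma 3.** *For a model graph, the spectrum of $A/\sqrt q$ lies in $[-2,2]$. On $\operatorname{Re}\zeta>2$, the functions $\zeta\mapsto\Gamma_\zeta(x,y)$ are bounded by $C$ and have a modulus of continuity depending only on $d$.*

*Proof.* Let $m+1/m=\zeta$ with $|m|<1$. Let $n_j(x,y)$ count non-backtracking walks of length $j$ from $x$ to $y$. Summing the Green function of the tree over a fibre of the universal cover gives, for large $|\zeta|$,
$$\Gamma_\zeta(x,y)=\frac m{1-m^2/q}\sum_{j\ge0}n_j(x,y)\Big(\frac{\sigma m}{\sqrt q}\Big)^j.$$
With at most one cycle available, $n_j(x,y)\le2$. So the right side is analytic for $\zeta\notin[-2,2]$, and is bounded and Lipschitz in $m$ on $|m|\le1$. All claims follow. ∎

We use four known results about $\mathbb P_0$. Statements (I2)–(I4) hold with probability $1-o(1)$.

- **(I1)** [HMY, Theorem 1.2] Each of $a_N(\Lambda_\pm-2)$ converges in law to the continuous distribution $\Phi$.
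- **(I2)** [HMY, Theorem 1.1] For each fixed $a>0$, we have $|\lambda_i-\gamma_i|\le N^{-2/3+a}$ for all $i\ge2$. Here the $\gamma_i$ are the classical locations for the Kesten–McKay law on $[-2,2]$, whose density vanishes like a square root at $\pm2$.
- **(I3)** [HY, eigenvector delocalization theorem] All unit eigenvectors have entries at most $(\log N)^{O(1)}/\sqrt N$ in absolute value.
- **(I4)** [HY, Proposition 2.1 and Theorem 4.2; see also HY2, §3] For some constant $b>0$, every ball of radius $b\log N$ has at most one cycle. Moreover, $(\zeta-A/\sqrt q)^{-1}(x,x)$ differs by $o(1)$ from the same entry for the tree extension of the ball about $x$. This is uniform in $x$ and in $|\zeta|\le3$, $\operatorname{Im}\zeta\ge N^{-2/3}$.

Fix $\varepsilon\in(0,1/100)$, to be chosen small at the end. Put
$$\tau=N^{-1/3},\qquad\eta=N^\varepsilon\tau^2,\qquad z=2+\eta,\qquad p=\lceil\varepsilon\log N\rceil,\qquad\nu=\lceil N^{3\varepsilon}\rceil.$$
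Choose the following in order, independently of $N$.

1. A small $\theta=\theta(d,\varepsilon)>0$, specified after Lemma 5.
2. A number $w\in(2,2.1)$ such that $|\Gamma_\zeta(x,y)-\Gamma_w(x,y)|\le\theta e^{-3/\varepsilon}$ for all $2<\zeta\le w$, in all model graphs.
3. A polynomial $P$, of degree $\ell\ge1$, with $|P(\lambda)-(w-\lambda)^{-1}|\le\theta$ on $[-d,(2+w)/2]$.
4. The integers $L=12(2\ell+1)$ and $k_0=100L$.

We write $U\preccurlyeq V$, or $U=O_\prec(V)$, if $|U|\le N^{C\varepsilon}V$ for all $N\ge N_0(d,c,\varepsilon)$. Thus $C^p$, $\nu$, powers of $\log N$ and all fixed constants are $\preccurlyeq1$.

A simple $d$-regular graph is *tame* if every ball of radius $L$ has at most one cycle. Graphs of girth at least $k_0$ are tame. Two graphs *differ on $S$* if $|S|\le12$ and their adjacency matrices agree outside $S\times S$.

For a function $M(i,j)$ of two finite variables, we use the standard factorization norm
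$$\|M\|_*=\inf\Big\{\max_i|U_i|\,\max_j|V_j|:\ M(i,j)=\langle U_i,V_j\rangle\Big\},$$
where the $U_i,V_j$ are Euclidean vectors. This norm bounds every entry and is at most the operator norm. For positive semidefinite $M$, it is at most the largest diagonal entry. Taking tensor products shows that it is submultiplicative under entrywise products.

## 3. The test function

For a simple $d$-regular graph $G$ and a sign $\sigma$, put
$$H=\frac\sigma{\sqrt q}\Big(A-\frac dN\mathbf 1\mathbf 1^{\mathsf T}\Big).$$
Its eigenvalues are $0$ and $\sigma\lambda_2,\dots,\sigma\lambda_N$. When $z-H$ is positive definite, define
$$R=(z-H)^{-1},\qquad R_w=(w-H)^{-1},\qquad D=R-R_w=(w-z)RR_w\succeq0,$$
$$y_x=\tau R^2(x,x),\qquad v_x=D(x,x)/\theta.$$
Here $R^2$ is the matrix square. Call $G$ *$K$-good* for the sign $\sigma$ if $z-H$ is positive definite and
$$\eta\|R\|\le2K,\qquad\|y\|_p\le K,\qquad\|v\|_p\le K.$$
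The $\ell^p$ norms are unnormalized.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. For $E_+,E_-\in[2-\eta,\,2+\eta/2]$, define
$$f(G)=\prod_{\sigma=\pm}\chi\big(\operatorname{tr}((z-E_\sigma)R)^\nu\big)\;\chi\big(\|y\|_p^p\big)\;\chi\big(\|v\|_p^p\big).$$
Set $f(G)=0$ if $z-H$ fails to be positive definite for either sign. If $f(G)>0$, then for both signs $G$ is $1$-good and $\Lambda_\sigma<E_\sigma$. Let $f_*$ denote $f$ with $E_\pm=2+\eta/2$.

**Lemma 4.** $\mathbb P_0(f_*=1)\to1$.

*Proof.* By (I2) with $a=\varepsilon/2$, the $i$th largest eigenvalue of $H$ is at most $2+\eta/4-C^{-1}(i/N)^{2/3}$. So the trace in $f_*$ is at most $N(2/3)^\nu=o(1)$.

By (I3), $R^2(x,x)\le(\log N)^{O(1)}\eta^{-1/2}$. Hence $y_x\le N^{-\varepsilon/4}$ and $\|y\|_p^p=o(1)$.

For $\zeta\in\{z,w\}$, replacing $\zeta$ by $\zeta+i\tau^2$ changes $(\zeta-H)^{-1}(x,x)$ by at most $\tau^2R^2(x,x)=o(1)$. Then replacing $H$ by $\sigma A/\sqrt q$ changes it by $O(1/N)$, since $d/\sqrt q>2.12$. Now (I4), Lemma 3 and the choice of $w$ give $v_x\le e^{-3/\varepsilon}+o(1)\le e^{-2/\varepsilon}$. Hence $\|v\|_p^p\le1/N$. ∎

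The rest of this section is deterministic. Write $P_G=P(\sigma A/\sqrt q)$. If $G$ is $K$-good with $K\ge1$, then
$$R=P_G+Z,\qquad\|Z\|_*\le3K\theta,\qquad\|R_w-P_G\|_*\le2\theta.\tag{1}$$
Indeed, $\|D\|_*\le K\theta$ and $\|R_w-P(H)\|\le\theta$, while $P(H)-P_G$ is a constant matrix with entries $O(1/N)$.

Below, primes refer to a second graph $G'$. The $S\times S$ block of $M$ is $M_S$, and such blocks are extended by zero when needed. The standard basis vectors are $\delta_x$.

**Lemma 5 (stability).** *There are $C_0=C_0(d)\ge2$ and $\theta_*=\theta_*(d,\varepsilon)>0$ with the following property for large $N$. Let $K\ge1$ and $K\theta\le\theta_*$. Suppose that $G,G'$ are tame and differ on $S$, and that $G$ is $K$-good. Then $G'$ is $C_0K$-good. With $\Delta=H'-H$,*
$$R'=R+RTR,\qquad T=(1-\Delta R_S)^{-1}\Delta,\qquad\|T\|+\|(1-\Delta(P_G)_S)^{-1}\|\le C.\tag{2}$$
*Moreover, $\rho_x:=\sum_{s\in S}(|R(x,s)|+|R_w(x,s)|)$ is at most $C$, and*
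$$y'_x\le2y_x+C\rho_x^2\max_Sy,\qquad v'_x\le2v_x+C\rho_x^2\max_Sv,\qquad|v'_x-v_x|\le C\rho_x^2/\theta.\tag{3}$$

*Proof.* The set of vertices within distance $\ell$ of $S$ is the same in $G$ and $G'$. Each component it induces has diameter at most $L$, and hence at most one cycle. The two tree extensions are therefore model graphs on a common vertex set. Their signed normalized adjacency operators have the form $\mathcal H$ and $\mathcal H+\Delta$.

For $0\le s\le1$, put $\Gamma^s=(z-\mathcal H-s\Delta)^{-1}$. Operator convexity of the inverse gives $0\preceq\Gamma^s\preceq(1-s)\Gamma^0+s\Gamma^1$. Hence $\|\Gamma^s_S\|\le C$ by Lemma 3. By the resolvent identity,
$$(1-s\Delta\Gamma^0_S)^{-1}=1+s\Delta\Gamma_S^s,$$
so this inverse has norm at most $C$.

Since $P$ has degree $\ell$, we have $(P_G)_S=P(\mathcal H)_S$. By (1) and the choices of $w$ and $P$, both $(P_G)_S$ and $R_S$ are within $5K\theta$ of $\Gamma^0_S$ entrywise. For small $\theta_*$, it follows that $1-s\Delta(P_G)_S$ and $1-s\Delta R_S$ have inverses of norm at most $C$.

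Thus $\det(z-H-s\Delta)=\det(z-H)\det(1-s\Delta R_S)$ never vanishes for $s\in[0,1]$. So $z-H'$ is positive definite, and the resolvent identity gives (2).

The same comparison at a single vertex gives $R(x,x)\le C$. Hence all entries of $R$ and $R_w$ are bounded by $C$. By (2), so are those of $R'$ and $R'_w$. In particular $\rho_x\le C$, and
$$R'_w=R_w+R_wT_wR_w,\qquad T_w=\Delta+\Delta R'_w\Delta,\qquad\|T_w\|\le C.$$
Subtracting this identity from (2) proves the last bound in (3).

For the other two bounds, use
$$R'\delta_x=R(\delta_x+TR\delta_x),\qquad D'=(w-z)R'R'_w=(1+RT)\,D\,(1+T_wR_w).$$
The vectors $TR\delta_x$ and $T_wR_w\delta_x$ are supported on $S$ and have norm at most $C\rho_x$. Cauchy–Schwarz and the triangle inequality for the forms $R^2$ and $D$ now give (3).

If $x$ is at distance greater than $\ell$ from $S$, then $\rho_x\le60K\theta$ by (1). The number of other vertices is bounded independently of $N$, and $N^{1/p}\le e^{1/\varepsilon}$. Taking $\theta_*\le e^{-1/\varepsilon}/60$ therefore gives $\|\rho\|_p\le C$ for large $N$. By (3), $\|y'\|_p$ and $\|v'\|_p$ are at most $CK$.

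Finally, the trace norm satisfies
$$\|RTR\|_{\rm tr}\le C\max_xR^2(x,x)\le CK/\tau.\tag{4}$$
Since $\eta/\tau\to0$, we get $\eta\|R'\|\le3K$. ∎

From now on, $\theta=\theta_*/C_0$.

**Lemma 6 (expansion).** *For each tame $G$ there is a function $r=r_G:[N]\to[0,\infty)$, compatible with relabelling, with*
$$\frac1N\sum_sr(s)\preccurlyeq\tau^2,$$
*such that every tame $G'$ differing from $G$ on $S$ satisfies*
$$|f(G')-f(G)|\preccurlyeq\sum_{s\in S}\sqrt{r(s)}.\tag{5}$$
*More precisely, if $G$ fails to be $C_0$-good for some sign, then $f(G')=f(G)=0$. Otherwise there are vectors depending only on $G$, with $|\alpha^\sigma_a|^2\preccurlyeq r(a)$ and $|\beta^\sigma_b|\preccurlyeq1$, such that*
$$f(G')-f(G)=\sum_\sigma\sum_{a,b\in S}T^\sigma(a,b)\langle\alpha^\sigma_a,\beta^\sigma_b\rangle+O_\prec\Big(\sum_{s\in S}r(s)\Big).\tag{6}$$

*Proof.* If $f(G')>0$, then $G$ is $C_0$-good for both signs, by Lemma 5 with the graphs exchanged. This settles the first case, in which we take $r=0$.

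Now suppose $G$ is $C_0$-good for both signs. For each sign put $u_x=y_x^{p-2}+v_x^{p-2}$. Hölder's inequality gives $\sum_xu_x\le2N^{2/p}C_0^p\preccurlyeq1$. Define
$$r(s)=\tau^2+\sum_\sigma\Big[\frac{u_s}\tau+\sum_xu_x\big(R(x,s)^2+R_w(x,s)^2\big)\Big].$$
Every row of $R$ or $R_w$ has squared norm at most $C_0/\tau$, and $1/(N\tau)=\tau^2$. This proves the bound on the mean of $r$. Together with (3), it also gives
$$\sum_x\max(y_x,y_x',v_x,v_x')^{p-2}\rho_x^2\preccurlyeq\sum_x\Big(u_x+\sum_{s\in S}u_s\Big)\rho_x^2\preccurlyeq\sum_{s\in S}r(s).\tag{7}$$
We treat the three kinds of factor in $f$ in turn.

*The trace factor.* Consider $M\mapsto\chi(\operatorname{tr}M^\nu)$ on positive semidefinite matrices. Its derivatives vanish unless $\|M\|\le1$. So its gradient $W$ has $\|W\|\le C\nu$, and its second derivative in a direction $M_1$ is at most $C\nu^2\|M_1\|_{\rm tr}^2$ in absolute value. By (4), this factor changes by
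$$(z-E_\sigma)\operatorname{tr}(WRTR)+O_\prec(\tau^2).$$
The linear term has the form in (6), with $\alpha_a=(z-E_\sigma)\tau^{-1/2}WR\delta_a$ and $\beta_b=\tau^{1/2}R\delta_b$. These satisfy $|\alpha_a|\preccurlyeq\tau$ and $|\beta_b|\le C$.

*The factor involving $y$.* By (2), and since $\tau|R^2(b,x)|\le C_0$,
$$y_x'-y_x=2\tau\sum_{a,b\in S}R(x,a)T(a,b)R^2(b,x)+O(\rho_x^2)=O(\rho_x).$$
Taylor's formula and (7) show that $\|y'\|_p^p-\|y\|_p^p$ has the form in (6), with
$$\alpha_a=\big(2p\,y_x^{(p-1)/2}R(x,a)\big)_x,\qquad\beta_b=\big(\tau y_x^{(p-1)/2}R^2(b,x)\big)_x.$$
These vectors satisfy the required bounds because $y_x^{p-1}\le C_0u_x$.

*The factor involving $v$.* By (3) and (7), $\|v'\|_p^p-\|v\|_p^p=O_\prec(\sum_Sr)$.

The square of each linear term is $O_\prec(\sum_Sr)$. Also,
$$\chi(x+a+b)=\chi(x)+\chi'(x)a+O(a^2+|b|).$$
Apply this and expand the product of the six factors, all of which lie in $[0,1]$. Taking direct sums of the vectors, with bounded coefficients depending only on $G$, gives (6). Finally, (5) follows from (6) and $|f(G')-f(G)|\le1$. ∎

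### Switchings

Call directed edges $e=(a,b)$ and $e'=(a',b')$ *far* if their distance exceeds $\ell$. *Switching* them replaces them by $\{a,b'\}$ and $\{a',b\}$, and gives a graph $G^{e,e'}$. Define
$$\nabla(e,e')=\begin{cases}f(G^{e,e'})-f(G)&\text{if }e,e'\text{ are far},\\0&\text{otherwise.}\end{cases}$$

If $G$ has girth at least $k_0$ and $e,e'$ are far, then $G^{e,e'}$ is tame. To see this, note that the vertices within distance $2L$ of the four endpoints induce a forest in $G$. After switching, they induce a graph with the same number of edges and at most two components, hence at most one cycle. Any radius-$L$ ball containing a cycle must contain a new edge, so it lies in this set.

Let $\mathrm{Av}_k$ denote the average over the first and last edges $(e,e')$ of a uniform non-backtracking walk with $k+1$ edges. Let $\mathrm{Av}_\infty$ denote the average over two independent uniform directed edges. In both cases each of the four endpoints is uniform on $[N]$.

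**Lemma 7 (cancellation).** *Let $G$ have girth at least $k_0$. There is a function $\mathcal L(e,e')$ with the following properties, where $S$ is the set of endpoints of $e,e'$.*

1. *$|\mathcal L|\preccurlyeq\sum_S\sqrt r$ for all pairs.*
2. *$|\nabla-\mathcal L|\preccurlyeq\sum_Sr$ for far pairs.*
3. *$|\mathrm{Av}_k\mathcal L-\mathrm{Av}_\infty\mathcal L|\preccurlyeq\tau q^{-k/2}$ for $1\le k\le g$.*

*Proof.* We may assume that $G$ is $C_0$-good for both signs, since otherwise $\mathcal L=0$ works. Index matrices by the endpoints $(s_1,\dots,s_4)=(a,b,a',b')$.

For far pairs, $\Delta$ and $(P_G)_S$ are fixed $4\times4$ matrices. The latter is the block diagonal matrix for two edges in disjoint $d$-regular trees. Thus $T_0=(1-\Delta(P_G)_S)^{-1}\Delta$ is a fixed matrix, and $\|T_0\|\le C$ by (2).

For *all* pairs, define
$$\widehat T(e,e')=\sum_{h\ge0}(T_0\widehat Z)^hT_0,\qquad\widehat Z=(Z(s_i,s_j))_{i,j\le4}.$$
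By (1), each entry of $\widehat Z$, as a function of $(e,e')$, has $\|\cdot\|_*\le3\theta_*$. We may assume that $\theta_*$ was chosen small enough, in terms of $d$, for the series to converge geometrically in this norm. Then $\|\widehat T_{ij}\|_*\le C$. For far pairs, $\widehat T=T$.

Set
$$\mathcal L(e,e')=\sum_\sigma\sum_{i,j\le4}\widehat T^\sigma_{ij}(e,e')\,\langle\alpha^\sigma_{s_i},\beta^\sigma_{s_j}\rangle.$$
Properties 1 and 2 follow from Lemma 6.

By taking tensor products, each of the 32 summands can be written as $\langle U_e,V_{e'}\rangle$ with $\|U\|_2\|V\|_2\preccurlyeq\tau$. These $L^2$ norms are for the uniform probability measure on directed edges. If $s_i$ and $s_j$ belong to the same edge, the scalar $\langle\alpha_{s_i},\beta_{s_j}\rangle$ is absorbed into that edge's vector.

Let $B$ be the non-backtracking matrix on directed edges. The transition matrix from $e$ to $e'$ under $\mathrm{Av}_k$ is $q^{-k}B^k$. Property 3 therefore follows, coordinate by coordinate and by Cauchy–Schwarz, from the estimate
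$$\|B^k\|_0\le Ckq^{k/2},\tag{8}$$
where $\|\cdot\|_0$ is the operator norm on mean-zero vectors.

We include the standard proof of (8). Let $A_j$ count non-backtracking walks of length $j\ge1$ between vertices. In terms of Chebyshev polynomials of the second kind,
$$A_j=q^{j/2}\big(\mathsf U_j-q^{-1}\mathsf U_{j-2}\big)\big(A/(2\sqrt q)\big).$$
Since $\Lambda_\pm<2+\eta$ and $g\sqrt\eta\to0$, we have $\|A_j\|_0\le Cjq^{j/2}$ for $j\le g$.

Let $I_h,I_t$ be the edge–vertex incidence matrices for heads and tails, and let $\Pi$ reverse edges. Then $B=I_hI_t^{\mathsf T}-\Pi$ and $A_j=I_t^{\mathsf T}B^{j-1}I_h$. Hence
$$I_t^{\mathsf T}B^j=A_jI_t^{\mathsf T}-I_t^{\mathsf T}B^{j-1}\Pi,\qquad B^j=I_hI_t^{\mathsf T}B^{j-1}-\Pi B^{j-1}.$$
All these maps preserve mean zero, and $\Pi$ is an isometry. Summing the first recursion gives $\|I_t^{\mathsf T}B^j\|_0\le C(j+1)q^{j/2}$. Summing the second gives (8). ∎

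## 4. Penalizing the shortest cycles

Give each vertex $d$ half-edges, and put $n=dN$. A *pairing* $J$ is a perfect matching of the half-edges, and it defines a multigraph. Fix $3\le k\le g$ and $0<t\le1$. Let $X(J)$ be the number of $k$-cycles, and define
$$\mu_{k,t}(J)\ \propto\ t^{X(J)}\,\mathbf 1\{\operatorname{girth}(J)\ge k\}.$$
Loops and double edges count as cycles of lengths 1 and 2. In Sections 4 and 5, $\mathbb P$ and $\mathbb E$ refer to $\mu_{k,t}$. All bounds are uniform in $k$ and $t$.

A *pattern* $F$ is a partial pairing with at most $(\log N)^2$ pairs. We view it as a graph on the set $V(F)$ of vertices it touches, and also as the event $F\subset J$. We condition only on patterns of positive probability.

**Lemma 8.** *If the patterns $F,Q$ use disjoint half-edges, then $\mathbb P(Q\mid F)\le2n^{-|Q|}$. Also $\mathbb EX\le tq^k$.*

*Proof.* First let $Q=\{\{a,b\}\}$, and let $J\supset F\cup Q$ have positive weight. Choose an ordered pair $(a',b')$ of $J\setminus F$ at distance greater than $k$ from $\{a,b\}$. There are at least $n-CN^c$ choices. Replace the two pairs by $\{a,a'\}$ and $\{b,b'\}$.

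This creates no cycle of length at most $k$. Indeed, a new cycle either contains an old path between the two removed edges, or has the total length of two old cycles. So the weight does not decrease. It increases by a factor of at least $1/t$ if $\{a,b\}$ lay on a $k$-cycle.

The new pairing contains $F$ and determines $(J,a',b')$. Hence $\mathbb P(Q\mid F)\le(n-CN^c)^{-1}$. Iterating over the pairs of a general $Q$ proves the first claim.

The same argument shows that a given $k$-cycle has probability at most $2tn^{-k}$. There are at most $(nq)^k/(2k)$ possible $k$-cycles, which proves the second claim. ∎

Taking $t<q^{-k}$ shows that some pairing has girth greater than $k$. By induction on $k$, all the measures $\mu_{k,t}$ and $\mathbb P_g$ are well defined.

An *ear* of $F$ in $J$ is a path in $J\setminus F$ of length between $1$ and $k$, whose ends lie in $V(F)$ and whose interior vertices do not. Its ends may coincide. Let $Y_F$ be the number of ears.

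There are at most $(d|V(F)|)^2(nq)^{j-1}$ possible ears of length $j$. Lemma 8 and $c<2/3$ give
$$\mathbb E[\#\text{ears of length}\le j\mid F]\preccurlyeq q^j/N,\qquad\mathbb E[Y_F\mid F]\preccurlyeq\tau.\tag{9}$$
If $Q,Q'$ are distinct ears of $F$, then some segment of $Q'$ is an ear of $F\cup Q$. Applying (9) twice gives the Bonferroni estimate
$$\mathbb E\big[\,|\mathbf 1\{Y_F=0\}-(1-Y_F)|\ \big|\ F\big]\le\sum_Q\mathbb P(Q\mid F)\,\mathbb P(Y_{F\cup Q}>0\mid F\cup Q)\preccurlyeq\tau^2,\tag{10}$$
where $Q$ runs over the possible ears of $F$.

We need three further facts.

**(A) Rewiring.** Let $F,\widetilde F$ use the same half-edges, and let neither contain a cycle shorter than $k$. Then $J\mapsto(J\setminus F)\cup\widetilde F$ carries $\mathbb P(\cdot\mid F,Y_F=0)$ exactly to $\mathbb P(\cdot\mid\widetilde F,Y_{\widetilde F}=0)$.

Indeed, the map preserves ears. When there is no ear, every cycle of length at most $k$ either lies in the pattern or avoids its vertices. So the map is a bijection that multiplies all weights by the same factor.

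**(B) Adding isolated edges.** Let $F^+$ be $F$ together with at most two disjoint edges on new vertices. Let $|\varphi|\le1$, and let $\varphi$ be invariant under relabellings that fix the half-edges at $V(F)$. Then
$$\mathbb E[\varphi\mid F^+]=\mathbb E[\varphi\mid F]+O_\prec(1/N).$$
Indeed, all choices of the $j\le2$ added directed edges give the same expectation. Summing over these choices counts each $J\supset F$ exactly $(1+O_\prec(1/N))n^j$ times.

**(C) Conditioning on a forest.** Let $F$ be a forest. Sample $J$ from $\mu_{k,t}$ and map $F$ into $J$ as follows. Send a root of each component to an independent uniform vertex. Then extend outwards, choosing distinct half-edges uniformly at each vertex. The image of each vertex of $F$ is uniform on $[N]$, given $J$.

Reveal the pairs as they are used. By Lemma 8, the map is injective with probability $1-O_\prec(1/N)$. Conditional on an injective image, the law of $J$ is $\mu_{k,t}$ conditioned on that image. Hence, up to relabelling and a total variation error $O_\prec(1/N)$, this procedure samples $\mathbb P(\cdot\mid F)$ with $F$ marked.

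Write $\bar f=f-\mathbb Ef$. For a forest $F$ and $s\in V(F)$, fact (C) and Lemma 6 give
$$\mathbb E[\bar f\mid F]=O_\prec(1/N),\qquad\mathbb E\big[\min(1,\sqrt{r_J(s)})\mid F\big]\preccurlyeq\tau.\tag{11}$$
Here we set $r_J=0$ when $J$ is not tame.

## 5. Decorrelation

**Lemma 9 (first-order decorrelation).** *Suppose that either*

*(i) $k\ge k_0$ and $F$ has cycle rank at most 2, or*

*(ii) $k<k_0$ and $F$ is a $k$-cycle.*

*Then $|\mathbb E[\bar f\mid F]|\preccurlyeq\tau$. In case (i), we also have $\mathbb E[\,|\nabla(e,e')|\mid F]\preccurlyeq\tau$ for any directed edges $e,e'$ of $F$.*

*Proof.* Choose at most two edges whose removal makes $F$ a forest. Add the same number of isolated edges to obtain $F^+$. Switch each chosen edge with one added edge. The result is a forest $\widetilde F$ on the same half-edges as $F^+$.

By (B), (A) and (9), we may compute the expectations as follows, at a cost $O_\prec(\tau)$. Sample $\widetilde J$ from $\mathbb P(\cdot\mid\widetilde F)$, discard the event that $\widetilde F$ has an ear, and put $J=(\widetilde J\setminus\widetilde F)\cup F^+$.

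In case (i), both graphs have girth at least $k_0$, so they are tame. In case (ii), they are tame except with probability $O_\prec(1/N)$. To see this, note that a non-tame graph contains a subgraph of bounded size with more edges than vertices. The patterns $F^+$ and $\widetilde F$ have bounded size and contain no such subgraph. So any occurrence uses more new edges than new vertices, and Lemma 8 bounds the expected number of occurrences by $O_\prec(1/N)$.

The graphs $J$ and $\widetilde J$ differ on at most eight specified vertices of $\widetilde F$. Apply (5) with base graph $\widetilde J$, followed by (11). This shows that replacing $f(J)$ by its decorrelated copy $f(\widetilde J)$ costs $O_\prec(\tau)$ in mean absolute value. By (11), this copy has mean $\mathbb Ef+O_\prec(1/N)$. The first claim follows.

In case (i), if $e,e'$ are far in $J$, then $J^{e,e'}$ is tame. It differs from $\widetilde J$ on at most twelve specified vertices of $\widetilde F$. Comparing both $f(J)$ and $f(J^{e,e'})$ with $f(\widetilde J)$ in the same way proves the second claim. ∎

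**Proposition 10 (second-order decorrelation).** *If $k\ge k_0$ and $\mathcal C$ is a $k$-cycle, then*
$$|\mathbb E[\bar f\mid\mathcal C]|\preccurlyeq\tau^2+\tau q^{-k/2}.$$

*Proof.* Let $F$ have cycle rank at most 1. Adding an ear $Q$ gives cycle rank at most 2, so Lemma 9 applies to $F\cup Q$. By (9) and (10),
$$\begin{aligned}\mathbb E[\bar f\,\mathbf 1\{Y_F=0\}\mid F]&=\mathbb E[\bar f\mid F]-\sum_Q\mathbb P(Q\mid F)\,\mathbb E[\bar f\mid F\cup Q]+O_\prec(\tau^2)\\&=\mathbb E[\bar f\mid F]+O_\prec(\tau^2).\end{aligned}\tag{12}$$
Similarly, for directed edges $e,e'$ of $F$,
$$\mathbb E[\,|\nabla|\,\mathbf 1\{Y_F>0\}\mid F]\le\sum_Q\mathbb P(Q\mid F)\,\mathbb E[\,|\nabla|\mid F\cup Q]\preccurlyeq\tau^2.\tag{13}$$

*Closing a path.* Let $F_1$ be a path $x_0x_1\cdots x_{k+1}$, with $e=(x_0,x_1)$ and $e'=(x_k,x_{k+1})$. Switching these edges gives a pattern $\mathcal C^+$ consisting of a $k$-cycle and an isolated edge. If $F_1$ has no ear, then $e,e'$ are far. So (A) gives
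$$\mathbb E[\bar f\mid\mathcal C^+,Y_{\mathcal C^+}=0]=\mathbb E[\bar f+\nabla\mid F_1,Y_{F_1}=0].$$
Both no-ear events have conditional probability $1-o(1)$, since the bound in (9) is a power of $\log N$ times $N^{c-1}$. Using (B), (11), (12) and (13), we obtain
$$|\mathbb E[\bar f\mid\mathcal C]|\preccurlyeq|\mathbb E[\nabla\mid F_1]|+\tau^2.\tag{14}$$

*Switching two unrelated edges.* Let $F_2$ consist of two disjoint edges $e,e'$. Switching them gives an isomorphic pattern. By (A) and invariance under relabelling, $\mathbb E[\nabla\mid F_2,Y_{F_2}=0]=0$. So (13) gives
$$|\mathbb E[\nabla\mid F_2]|\preccurlyeq\tau^2.\tag{15}$$

*Comparing the two.* By (C),
$$\mathbb E[\nabla\mid F_1]-\mathbb E[\nabla\mid F_2]=\mathbb E[\mathrm{Av}_k\nabla-\mathrm{Av}_\infty\nabla]+O_\prec(1/N).$$
Under either average, with $J$ random, the edges fail to be far with probability $O_\prec(1/N)$. This follows from (C) and (9), because failure requires an ear of length at most $\ell$.

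Each endpoint is uniform given $J$. Properties 1 and 2 of Lemma 7, with Cauchy–Schwarz on the exceptional event, therefore give for either average
$$\mathbb E\,\mathrm{Av}|\nabla-\mathcal L|\preccurlyeq\tau^2+\tau N^{-1/2}\preccurlyeq\tau^2.$$
Property 3 now yields
$$|\mathbb E[\nabla\mid F_1]-\mathbb E[\nabla\mid F_2]|\preccurlyeq\tau^2+\tau q^{-k/2}.$$
Together with (14) and (15), this proves the proposition. ∎

## 6. Proof of Theorem 1

Differentiating the finite sum that defines the expectation gives
$$\frac{d}{dt}\mathbb E_{\mu_{k,t}}f=\frac1t\operatorname{Cov}(f,X)=\frac1t\sum_{\mathcal C}\mathbb P(\mathcal C)\,\mathbb E[\bar f\mid\mathcal C],$$
where $\mathcal C$ runs over the possible $k$-cycles. By Lemma 8 and Proposition 10, this is
$$O_\prec\big(q^k\tau^2+q^{k/2}\tau\big)$$
for $k\ge k_0$. Lemma 9 gives the same bound for $k<k_0$, since $q^k$ is then bounded.

Each simple graph arises from the same number of pairings. Hence $\mu_{3,1}$ induces $\mathbb P_0$. As $t\downarrow0$, the measure $\mu_{k,t}$ tends to $\mu_{k+1,1}$, which induces $\mathbb P_k$. Integrating over $t\in(0,1]$ and summing over $3\le k\le g$, we find
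$$|\mathbb E_gf-\mathbb E_0f|\le N^{C\varepsilon}\big(N^{c-2/3}+N^{c/2-1/3}\big).\tag{16}$$
The constant $C$ depends only on $d$. Since $c<2/3$, we can choose $\varepsilon$ so that the right side tends to zero. The bound is uniform in $E_\pm$. By Lemma 4, $f_*$ then has expectation $1-o(1)$ under both $\mathbb P_0$ and $\mathbb P_g$.

It remains to remove the smoothing. For $E=(E_+,E_-)$, write $f_E$ for the test function, and put
$$\mathcal E(E)=\{\Lambda_+<E_+,\ \Lambda_-<E_-\},\qquad\xi=N^{-2/3-\varepsilon}.$$
Shifts by $\xi$ apply to both coordinates.

On $\mathcal E(E-\xi)$, every eigenvalue of $(z-E_\sigma)R$ lies between $0$ and $(1+N^{-2\varepsilon}/2)^{-1}$. Since $\nu\ge N^{3\varepsilon}$, both trace factors of $f_E$ equal $1$ on this event. The other factors do not depend on $E$. Therefore
$$f_*\,\mathbf 1_{\mathcal E(E-\xi)}\le f_E\le\mathbf 1_{\mathcal E(E)}.$$

Take $E_\sigma=2+s_\sigma/a_N$. For large $N$, both $E$ and $E+\xi$ lie in the allowed range. Applying (16) to $f_E$ and $f_{E+\xi}$ gives
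$$\mathbb P_0(\mathcal E(E-\xi))-o(1)\ \le\ \mathbb P_g(\mathcal E(E))\ \le\ \mathbb P_0(\mathcal E(E+\xi))+o(1).$$
Since $a_N\xi\to0$, (I1) shows that both outer terms equal $\mathbb P_0(\mathcal E(E))+o(1)$. This proves Theorem 1, and with it Corollary 2. ∎
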